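\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\one{\mathbf 1}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}

\begin{document}

\title[Flat Surfaces: $L^p$ Theory]
{Maximal Functions and Singular Integrals Associated to Flat Surfaces:\\
$L^p$ Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maximal functions and singular integrals associated to surfaces
which are definable in an o-minimal structure. These include the
surfaces given by finite formulas in exponentials, logarithms and
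restricted analytic functions, however flat. No curvature, convexity or
symmetry is assumed. We prove that the maximal function associated to
every such $C^1$ surface, of any dimension and codimension, is bounded
on $L^p$ for all $p>1$. For $C^2$ hypersurfaces we find one cancellation
condition which is necessary and sufficient for the singular integral to
be bounded on $L^p$, whatever $1<p<\infty$. In arbitrary codimension we
characterize $L^2$ boundedness.
\end{abstract}

\maketitle

\section{Introduction}

The object of this paper is an $L^p$ theory for maximal functions and
singular integrals associated to surfaces which may be infinitely flat.
Let $\Gamma$ map the unit ball of $\R^d$ into $\R^n$. We always assume
that
\begin{equation}\label{holder}
|\Gamma(t)|\le C|t|^\alpha
\end{equation}
for some $\alpha>0$, which is automatic if $\Gamma$ is $C^1$ and
$\Gamma(0)=0$. For $f\in C_c^\infty(\R^n)$ put
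\begin{align*}
Mf(x)&=\sup_{0<h\le1}\frac1{h^d}\int_{|t|\le h}|f(x-\Gamma(t))|\,dt,\\
Hf(x)&=\lim_{\epsilon\to0}\int_{\epsilon\le|t|\le1}f(x-\Gamma(t))K(t)\,dt .
\end{align*}
Here $K$ is a Calder\'on--Zygmund kernel on $\R^d$: it is $C^1$ away
from the origin, homogeneous of degree $-d$, and has mean value zero on
the unit sphere.

Both operators are bounded on $L^p$, $1<p<\infty$, when $\Gamma$ is
smooth and of finite type; see \cite{SW,St2,CNSW}. Smoothness alone is
not enough, even for $M$ \cite{SW}. For flat curves there is an
extensive theory based on convexity and doubling conditions
\cite{NVWW1,Ca,CCVWW,CVWW,Z}. For flat surfaces of dimension $d\ge2$,
the results known to us require the flatness to enter in a prescribed
way, usually through a function of one variable. Surfaces of revolution
were treated in \cite{KWWZ}. Wainger, Wright and Ziesler \cite{WWZ}
considered the hypersurfaces $(t,\varphi(\psi(t)))$ with $\psi$ convex
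and of finite type. They determined when $H$ is bounded on $L^2$ for
every $C^1$ function $\varphi$. They also obtained $L^p$ bounds for $H$
and $M$ when $\psi$ is approximately homogeneous of degree $\ell$ and
$\varphi(s^\ell)$ is convex. The examples of \cite{SWWZ} show that in
general $L^2$ boundedness does not imply $L^p$ boundedness.

We shall see that no particular form need be imposed on $\Gamma$, once
infinite oscillation is ruled out. An \emph{o-minimal structure} is a
collection of subsets of the spaces $\R^k$, called \emph{definable},
with the following properties. It contains the semialgebraic sets, it is
closed under Boolean operations, products and coordinate projections,
and its members in $\R$ are finite unions of points and intervals. A
mapping is definable if its graph is. We fix an arbitrary such
structure. By \cite{DMM} there is one which contains $\exp$, $\log$ and
the restrictions of real analytic functions to compact boxes. It then
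contains everything built from these in finitely many steps by algebraic
operations, composition, differentiation, inversion and definition by
cases. Our first result is the following.

\begin{theorem}\label{T1}
If $\Gamma$ is definable, then
$$
\|Mf\|_{L^p}\le A_p\|f\|_{L^p},\qquad 1<p\le\infty .
$$
\end{theorem}

\begin{remarks}\mbox{}
\begin{itemize}
\item[(1)] It follows that for $f\in L^p_{\rm loc}$, $p>1$, the averages
of $f(x-\Gamma(t))$ over $|t|\le h$ tend to $f(x)$ almost everywhere as
$h\to0$.
\item[(2)] No weaker definable modulus of continuity can replace
\eqref{holder}. Let $\mu$ be definable, continuous and increasing, with
$\mu(0)=0$, and not $O(r^\alpha)$ for any $\alpha>0$. Then
$r\mu'(r)/\mu(r)\to0$, so $\mu(r/2)/\mu(r)\to1$. Take
$\Gamma(t)=\mu(|t|)$ and $f=\one_{[0,\delta\mu(h)]}$, with $h$ small
depending on $\delta$. Then $Mf\ge c_d>0$ on $(0,\mu(h))$. Hence $M$ is
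unbounded for every $p<\infty$.
\item[(3)] For $d=1$ the theorem is close to the results of \cite{CVWW}.
The case $d\ge2$ does not follow from these by the method of rotations,
as the next example shows.
\end{itemize}
\end{remarks}

\begin{example}\label{E1}
For $t=(r\cos\theta,r\sin\theta)$ let
$$
\psi(t)=\epsilon\log(1+r^2/\epsilon),\qquad
\epsilon=\exp\big(-e^{1/|\sin\theta|}\big),
$$
with $\psi=0$ when $t_2=0$. Then $\psi$ is definable and
$0\le\psi\le|t|^2$, so Theorem \ref{T1} applies to $(t,\psi(t))$. Now
fix $\theta$ and test the maximal function of the plane curve $(r,\psi)$
on the rectangle $[-1,1]\times[0,2\epsilon]$. Its $L^p$ norm is at least
a constant times $(\log1/\epsilon)^{1/p}$, which is not integrable in
$\theta$ for any $p<\infty$.
\end{example}

We turn to singular integrals, beginning with hypersurfaces. A linear
change of coordinates puts every $C^2$ graph through the origin in the
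form considered in the next theorem.

\begin{theorem}\label{T2}
Let $\Gamma(t)=(t,\psi(t))$, where $\psi$ is real valued and definable,
and $|\psi(t)|\le C|t|^{1+\epsilon}$ for some $\epsilon>0$. The
following are equivalent.
\begin{itemize}
\item[(i)] $H$ is bounded on $L^p$ for some $p$, $1<p<\infty$.
\item[(ii)] $H$ is bounded on $L^p$ for all $p$, $1<p<\infty$.
\item[(iii)] The integrals
\begin{equation}\label{canc}
\cK(a,b)=\int_{\{|t|\le a,\ |\psi(t)|>b\}}K(t)\,dt
\end{equation}
are bounded uniformly for $0<a\le1$ and $b>0$.
\end{itemize}
\end{theorem}

For a large class of surfaces condition (iii) holds for every kernel.

\begin{theorem}\label{T3}
Let $\psi\ge0$ be definable and convex, with $\psi(0)=0$ and
$\psi(-ct)\le\psi(t)$ for some $0<c\le1$ and all $|t|\le1$. Let
$\varphi$ be definable, with $|\varphi(\psi(t))|\le C|t|^{1+\epsilon}$.
If $\Gamma(t)=(t,\varphi(\psi(t)))$, then for every $K$
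$$
\|Hf\|_{L^p}\le A_p\|f\|_{L^p},\qquad 1<p<\infty .
$$
\end{theorem}

\begin{remarks}\mbox{}
\begin{itemize}
\item[(1)] The inequality $\psi(-ct)\le\psi(t)$ holds if $\psi$ is even.
It also holds if $\psi$ is smooth and of finite type, since the normal
form of Schulz \cite{Sc} gives $\psi(-t)\le C\psi(t)$. So Theorems
\ref{T1} and \ref{T3} give all the $L^p$ bounds for the hypersurfaces of
\cite{WWZ} whenever $\varphi\in C^1$ and $\psi$ are definable. In this
case neither the convexity of $\varphi(s^\ell)$ nor the additional
cancellation condition of \cite{WWZ} is needed.
\item[(2)] Theorem \ref{T2} fails for $\epsilon=0$. If $d=1$ and
$\psi(t)=|t|/\log(e/|t|)$, then $\cK\equiv0$, but $H$ is unbounded on
$L^2$ by \cite{NVWW1}.
\end{itemize}
\end{remarks}

\begin{example}
Let $\psi(t)=e^{-1/t_1}$ for $t_1>0$ and $\psi(t)=0$ otherwise. Then
(iii) holds exactly when $K$ has mean value zero on the hemisphere
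$\{|t|=1,\ t_1>0\}$.
\end{example}

Finally we consider singular integrals in arbitrary codimension,
assuming only \eqref{holder}.

\begin{theorem}\label{T4}
If $\Gamma$ is definable, then $H$ is bounded on $L^2$ if and only if
$$
\sup_{\zeta\in\R^n}\Big|\int_{\{|t|\le1,\ |\zeta\cdot\Gamma(t)|>1\}}
K(t)\,dt\Big|<\infty .
$$
\end{theorem}

\begin{theorem}\label{T5}
If $\Gamma$ is definable and odd, and $K$ is odd, then $H$ is bounded on
$L^p$ for $1<p<\infty$.
\end{theorem}

We do not know whether the condition of Theorem \ref{T4} always implies
$L^p$ boundedness.

The proofs rest on Proposition \ref{P8}. After the removal of a set of
finite measure for $|t|^{-d}dt$, a definable surface is swept out by
slightly bent rays, on which a doubling condition holds with uniform
constants. The amount of bending is dictated by a gradient inequality,
which we prove by the method of Kurdyka \cite{Ku}. The doubling
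condition is a version of the one in \cite{CCVWW,CVWW}, and involves the
functions $h_j$ of \cite{NVWW2}. The idea of obtaining dilations from a
differential equation comes from \cite{CVWW}, and the Fourier transform
arguments follow \cite{NSW,DR}. For an earlier use of o-minimality in
estimating oscillatory integrals, see \cite{BGZZ}.

Section 2 treats a model example and the case of doubling curves.
Theorem \ref{T1} is proved in section 3, Theorems \ref{T2} and \ref{T3}
in section 4, and Theorems \ref{T4} and \ref{T5} in section 5. A
Littlewood--Paley inequality for Gaussians is given in the appendix.

\section{Special Cases}

Apart from a null set, $\R^d$ is the union of $2d$ cones, in each of
which one coordinate has a fixed sign and is the largest in modulus. We
shall always argue in the cone
\begin{equation}\label{coord}
t=e^{-s}(1,\omega),\qquad \omega\in(-1,1)^{d-1},
\end{equation}
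the others being treated in the same way. In these coordinates
$dt=e^{-ds}\,ds\,d\omega$ and $K(t)\,dt=K(1,\omega)\,ds\,d\omega$, and
$|t|^{-d}dt$ is comparable to $ds\,d\omega$.

Our first special case explains the main idea. Let $d=2$, and consider
the function $e^{-J(\omega)}$ in the region $\omega>0$, $s<J(\omega)$.
Here $J$ is smooth, convex and strictly decreasing, with $J(0+)=\infty$.
This is a simplified form of Example \ref{E1}. The function is at most
$e^{-s}$, but it stays constant on each ray for a time $J(\omega)$ which
need not be integrable. Let $\tau$ be the inverse of $J$. In our region
$\omega<\tau(s)$, so along the curves $\omega=z+\tau(s)$ we have
$$
\frac{d}{ds}J(\omega)=\frac{J'(\omega)}{J'(\tau(s))}\ge1 .
$$
Thus the function decays at a uniform exponential rate along these
curves. Since $\tau$ is bounded and $(s,z)\mapsto(s,z+\tau(s))$
preserves measure, they can take the place of the rays in the method of
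rotations.

The second special case is that of the curves to which everything will
be reduced. Call a curve $\gamma:I\to\R^n$ on an interval $I$
\emph{$(c,N)$-doubling} if there are $C^1$ curves
$V_1=\gamma,V_2,\dots,V_r$, with $r\le n$, and continuous real functions
$\lambda_1,\dots,\lambda_r$ such that, with $V_{r+1}=0$,
\begin{equation}\label{casc}
V_j'=\lambda_j(V_j-V_{j+1}),\qquad|\lambda_j|\ge c,\qquad1\le j\le r,
\end{equation}
and such that for all $\zeta_1,\dots,\zeta_r\in\R^n$ the function
$\sum\zeta_j\cdot V_j'$ is monotone on each of $N$ intervals covering
$I$. This property is preserved by linear maps of $\R^n$.

For example, let $\gamma(s)=(t,\varphi(t))$ with $t=e^{-s}$. We can take
$\lambda_1=-1$ and $V_2=(0,-h)$, where $h=t\varphi'-\varphi$. Then
\eqref{casc} asks for $|th'|\ge c|h|$, as in \cite{CCVWW}. Note that in
general the $\lambda_j$ may be unbounded and may have different signs.

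\begin{proposition}\label{P6}
Let $\gamma$ be $(c,N)$-doubling on $I$, let $I'\subset I$ be a compact
interval, and suppose that $\sup|\beta|+\int_I|\beta'|\le1$. The
following hold with bounds depending only on $n,c,N$ and $p$.
\begin{itemize}
\item[(a)] The operator
$\sup_a\int_{I\cap[a,a+1]}|f(x-\gamma(s))|\,ds$ is bounded on $L^p$,
$1<p\le\infty$.
\item[(b)] $\int_{I'}\beta(s)\big[e^{-i\zeta\cdot\gamma(s)}
-\one_{\{|\zeta\cdot\gamma(s)|\le1\}}\big]ds$ is a bounded function of
$\zeta$.
\item[(c)] $\int_{I'}\beta(s)\sin(\zeta\cdot\gamma(s))\,ds$ is a Fourier
multiplier of $L^p$, $1<p<\infty$.
\end{itemize}
\end{proposition}

We shall use the following standard fact several times. Let $\nu_k$ be
measures of uniformly bounded total variation, and suppose that
$\sup_k|\nu_k|*|f|$ is bounded on $L^q$. Then
\begin{equation}\label{vv}
\Big\|\Big(\sum_k|\nu_k*f_k|^2\Big)^{1/2}\Big\|_p\lesssim
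\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\end{equation}
for $1/p=1/2+1/(2q)$, by interpolation between $L^1(\ell^1)$ and
$L^q(\ell^\infty)$. If the hypothesis holds for all $q>1$, then duality
gives \eqref{vv} for all $1<p<\infty$.

\begin{proof}[Proof of Proposition \ref{P6}]
We may assume that $I=I'=[a_0,a_1]$.

\emph{Step 1: the dilations.} We first construct an exponential
dichotomy (compare \cite{Co}). Let $\cU$ be the $r$-dimensional space of
real solutions $u=(u_1,\dots,u_r)$ of
$$
u_j'=\lambda_j(u_j-u_{j+1}),\qquad u_{r+1}=0 .
$$
Each $\lambda_j$ has constant sign. For $u\in\cU$ put
$$
e_+=\max_{\lambda_j>0}4^j|u_j|,\qquad e_-=\max_{\lambda_j<0}4^j|u_j|,
$$
an empty maximum being $0$. If $u\ne0$, these never vanish together.
Suppose that $e_-\le2e_+$ at some point and that $j$ attains the maximum
in $e_+$. Then $|u_{j+1}|\le|u_j|/2$, and so $|u_j|'\ge c|u_j|/2$. This
and the symmetric argument give, almost everywhere,
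$$
e_+'\ge\tfrac c2e_+\ \text{ where }e_-\le2e_+,\qquad
e_-'\le-\tfrac c2e_-\ \text{ where }e_+\le2e_- .
$$
In particular $e_-/e_+$ decreases as long as it lies in $[1/2,2]$.

Consider the subspaces $\cU^+=\{u:e_-(a_0)=0\}$ and
$\cU^-=\{u:e_+(a_1)=0\}$. By the last remark, on all of $I$ we have
$e_-\le e_+/2$ for $u\in\cU^+$, and $e_+\le e_-/2$ for $u\in\cU^-$. So
the two subspaces meet only in $0$, and counting dimensions gives
$\cU=\cU^+\oplus\cU^-$. Write $u=u^++u^-$. At a point where
$e_+(u^+)\ge e_-(u^-)$ we have $e_+(u)\ge e_+(u^+)/2$. At any other
point $e_-(u)\ge e_-(u^-)/2$. Therefore
$$
|u(s)|\sim|u^+(s)|+|u^-(s)| .
$$
Moreover, for $s\le s'$,
$$
|u^+(s')|\gtrsim e^{c(s'-s)/2}|u^+(s)|,\qquad
|u^-(s)|\gtrsim e^{c(s'-s)/2}|u^-(s')| .
$$

From now on $u$ is the solution $u_j=\zeta\cdot V_j$, which depends
linearly on $\zeta\in\R^n$. Let $L$ be a large constant. Cut $I$ into
intervals $J_k=[s_k,s_{k+1}]$ of length $L$ and a shorter remainder. The
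remainder contributes a bounded amount to (a), (b) and (c), and we
ignore it. The quadratic forms
$$
A_k(\zeta)=|u^+(s_k)|^2,\qquad B_k(\zeta)=|u^-(s_k)|^2
$$
satisfy $A_{k+1}\ge4A_k$ and $B_k\ge4B_{k+1}$ if $L$ is large enough.
Extend both sequences to all $k\in\Z$ as geometric progressions, keeping
these inequalities. Put $X_{k,l}=A_{k+l}+B_{k-l}$. Then
\begin{equation}\label{X}
X_{k,l+1}\ge4X_{k,l},\qquad
X_{k,-1}\lesssim|u(s)|^2\lesssim X_{k,1}\quad\text{for }s\in J_k .
\end{equation}

\emph{Step 2: oscillatory integrals.} Suppose that $|u_j'|\le E$ on an
interval of length $\ell\le L$. By \eqref{casc}, $w=u_j-u_{j+1}$
satisfies $|w|\le E/c$ there. Choose a subinterval of length $\ell/N$ on
which $w'$ is monotone. The mean value theorem, applied in its two outer
thirds, gives $|w'|\lesssim E/\ell$ on its middle third. Hence
$|u_{j+1}'|\lesssim E/\ell$ on that middle third.

Iterate this, starting from an interval of length $\ell$ in $J_k$ on
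which $|u_1'|\le E$. We find a point at which
$|u_j-u_{j+1}|\lesssim E\ell^{-n}$ for all $j\le r$. Since $u_{r+1}=0$,
we have $|u|\lesssim E\ell^{-n}$ at this point. By \eqref{X},
$$
|\{s\in J_k:|u_1'(s)|\le E\}|\lesssim\big(EX_{k,-1}^{-1/2}\big)^{1/n}.
$$
Take $E=X_{k,-1}^\delta$ with $\delta=1/(2n+2)$, so that the right side
is $1/E$. The rest of $J_k$ consists of boundedly many intervals on
which $u_1'$ is monotone and $|u_1'|>E$. Van der Corput's lemma
\cite[Ch.~VIII]{St2} then gives
\begin{equation}\label{vdc}
\Big|\int_{J_k}\beta e^{-iu_1}\,ds\Big|+|\{s\in J_k:|u_1|\le1\}|
\lesssim X_{k,-1}^{-\delta}.
\end{equation}

Let $\rho_k=\min(1,X_{k,1}^{1/2},X_{k,-1}^{-\delta})$. According as
$A_{k+1}\ge B_{k-1}$ or not, $\rho_k$ is at most a constant times
$$
\min(1,A_{k+1}^{1/2},A_{k-1}^{-\delta})\quad\text{or}\quad
\min(1,B_{k-1}^{1/2},B_{k+1}^{-\delta}).
$$
Summing geometric series, we get
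\begin{equation}\label{rho}
\sum_k\rho_k(\zeta)^{1/2}\le C .
\end{equation}
The integrand in (b) is at most $\min(2,|u_1|)$ in modulus. So by
\eqref{X} and \eqref{vdc} its integral over $J_k$ is $O(\rho_k)$. This
proves (b).

\emph{Step 3: the $L^p$ bounds.} Let $S_j$ and $S_j'$ be the operators
with multipliers $e^{-A_j}$ and $e^{-B_j}$. They are convolutions with
probability measures. Let $D_{k,l}$ denote both the multiplier
$e^{-X_{k,l}}-e^{-X_{k,l+1}}$ and the corresponding operator. Then
$$
D_{k,l}=S'_{k-l}(S_{k+l}-S_{k+l+1})+S_{k+l+1}(S'_{k-l}-S'_{k-l-1}).
$$
Lemma \ref{L9} of the appendix and \eqref{vv} give, uniformly in $l$,
\begin{equation}\label{LP}
\Big\|\Big(\sum_k|D_{k,l}f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,
\qquad1<p<\infty .
\end{equation}

We have $0\le D_{k,l}\le\min(X_{k,l+1},e^{-X_{k,l}})$. Also
$X_{k,1}\le4^{1-l}X_{k,l}$ for $l\ge1$, and
$X_{k,-1}\ge4^{|l|-2}X_{k,l+1}$ for $l\le-2$. Hence
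$\rho_kD_{k,l}\lesssim4^{-\delta|l|}$ for all $l$, and by \eqref{rho}
\begin{equation}\label{orth}
\sum_k\rho_kD_{k,l}\lesssim2^{-\delta|l|}.
\end{equation}
Finally $\sum_lD_{k,l}(\zeta)=1$ unless $X_{k,0}(\zeta)=0$. In the
latter case $u\equiv0$ and $\rho_k(\zeta)=0$.

Define measures $\sigma_k$ by
$$
\widehat{\sigma_k}(\zeta)=\int_{J_k}\beta(s)
\big(e^{-i\zeta\cdot\gamma(s)}-e^{-X_{k,0}(\zeta)}\big)\,ds .
$$
By \eqref{X} and \eqref{vdc}, $|\widehat{\sigma_k}|\lesssim\rho_k$. To
prove (a) take $\beta=1$, and put
$$
\mu^*f(x)=\sup_k\int_{J_k}|f(x-\gamma(s))|\,ds,\qquad
gf=\Big(\sum_k|\sigma_k*f|^2\Big)^{1/2}.
$$
Then $\mu^*f\le g(|f|)+L\sup_kS_kS_k'|f|$. The last term is bounded on
every $L^p$, $p>1$, by Lemma \ref{L9}. By \eqref{rho}, $g$ is bounded on
$L^2$, and so is $\mu^*$.

Suppose that $\mu^*$ is bounded on $L^q$ with $1<q\le2$, and let
$1/p_0=1/2+1/(2q)$. By \eqref{vv} and \eqref{LP}, the operators
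$$
f\mapsto\Big(\sum_k|\sigma_k*D_{k,l}f|^2\Big)^{1/2}
$$
are bounded on $L^{p_0}$ uniformly in $l$. By \eqref{orth} their $L^2$
norms are $O(2^{-\delta|l|})$. Interpolating and summing in $l$, we see
that $g$, and hence $\mu^*$, is bounded on $L^p$ for $p_0<p\le2$.
Repeating the argument reaches every $p$ in $(1,2]$. Interpolation with
$L^\infty$ completes the proof of (a).

For (c) we return to a general $\beta$ and write
$$
\sum_k\sigma_k*f=\sum_{l,l'}\ \sum_kD_{k,l'}(\sigma_k*D_{k,l}f).
$$
By (a), \eqref{vv}, \eqref{LP} and the dual of \eqref{LP}, the inner sum
is bounded on each $L^p$, $1<p<\infty$, uniformly in $l,l'$. By
\eqref{orth} its $L^2$ norm is $O(2^{-\delta\max(|l|,|l'|)})$. So
$\sum\widehat{\sigma_k}$ is a multiplier of $L^p$, by interpolation. Its
odd part is $-i\sum_k\int_{J_k}\beta\sin(\zeta\cdot\gamma)\,ds$, and (c)
follows.
\end{proof}

\section{Proof of Theorem \ref{T1}}

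By a theorem of Speissegger \cite{Sp}, every o-minimal structure is
contained in one in which $\exp$ is definable. So we may assume that
$\exp$ is definable. We need the following standard facts, for which see
\cite{D,DM}. A \emph{definable family} is the family of fibres of a
single definable set or function.

\begin{itemize}
\item[(D1)] Derivatives, suprema, interiors and, in general, all objects
described from definable ones by first order formulas are definable. A
definable set differs from its interior by a null set. For each $k$, a
definable function is $C^k$ on a definable open subset of its domain
having full measure.
\item[(D2)] For a definable family of subsets of $\R$ there is an $N$
such that each member is a union of at most $N$ points and intervals.
For a definable family of functions of one variable there is an $N$ such
that the domain of each member is a union of at most $N$ points and
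intervals on which that member is $C^1$ and monotone.
\item[(D3)] From a definable family of nonempty sets one can select a
point of each by a definable function.
\item[(D4)] A definable function $g(s)$ is $C^k$ and monotone for large
$s$, and so has a limit in $[-\infty,\infty]$ as $s\to\infty$.
\end{itemize}

If $g$ is bounded and definable, then $sg'(s)\to0$, since this
expression has a limit and a nonzero limit would make $g$ unbounded.
Also (D2) implies that, for $g$ in a fixed definable family,
\begin{equation}\label{slow}
|\{s:|g(s)|\le A,\ |g'(s)|\ge B\}|\le2NA/B .
\end{equation}

The next lemma tells us how much the rays must be bent. The variable $W$
will stand for the derivatives of the bent ray.

\begin{lemma}\label{L7}
Let $\kappa>0$. Let $F(s,\omega,W)$ be definable and $C^1$ on an open
set on which $\omega$ and $W$ are bounded. Then there are $s_0$ and a
definable $C^1$ function $\tau$ on $[s_0,\infty)$, nonincreasing and
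tending to $0$, such that
$$
|\partial_sF|+|\tau'(s)|\,|\nabla_\omega F|\ge\kappa/2
$$
at all points where $s\ge s_0$, $|F|\ge\kappa s$ and $|\nabla_WF|\le s$.
\end{lemma}

\begin{proof}
Let $Y_s$ be the set of $(\omega,W)$ at which $|F|\ge\kappa s$,
$|\nabla_WF|\le s$ and $|\partial_sF|<\kappa/2$. If $Y_s$ is empty for
all large $s$, take $\tau=0$. Otherwise $Y_s$ is nonempty for all large
$s$, and we let $T(s)=\inf_{Y_s}|\nabla_\omega F|$. By (D3) there is a
definable curve $(\omega(s),W(s))\in Y_s$ along which
$|\nabla_\omega F|\le T(s)+1$.

The function $\phi(s)=F(s,\omega(s),W(s))$ satisfies
$|\phi|\ge\kappa s$. Since $|\phi'|$ has a limit, this limit is at least
$\kappa$. On the other hand
$$
|\phi'|\le\kappa/2+|\omega'|(T+1)+s|W'|,
$$
and $|\omega'|$ and $s|W'|$ tend to $0$. Hence
$2|\omega'(s)|T(s)\ge\kappa/2$ for large $s$. The coordinates of
$\omega(s)$ are eventually monotone. So the function
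$\tau(s)=2\sum_i|\omega_i(s)-\omega_i(\infty)|$ has
$-\tau'\ge2|\omega'|$ for large $s$, and it has the required properties.
\end{proof}

For finitely many functions $F$ one $\tau$ suffices, namely the sum of
the individual ones. We come to the main step.

\begin{proposition}\label{P8}
Let $\Phi$ be a definable mapping from
$X=(0,\infty)\times(-1,1)^{d-1}$ to $\R^n$, with
$|\Phi(s,\omega)|\le Ce^{-\alpha s}$. Then $X$ is the disjoint union of
a set $\cE$ of finite measure and finitely many definable sets $G$, each
of which has the following property.

There are constants $c,N,s_0$ and a $C^1$ mapping
$b:[s_0,\infty)\to\R^{d-1}$ with $\int|b'|<\infty$, such that $s>s_0$ on
$G$ and, for every $z\in\R^{d-1}$, the set
$$
G_z=\{s:(s,z+b(s))\in G\}
$$
is a union of at most $N$ points and intervals. On each of these
intervals the curve $\gamma(s)=\Phi(s,z+b(s))$ is $(c,N)$-doubling, and
its first coordinate either vanishes identically or satisfies
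$|\gamma_1'|\ge c|\gamma_1|>0$.
\end{proposition}

Since $b$ is bounded, $G_z$ is empty for $z$ outside a bounded set $Z$,
and
\begin{equation}\label{fub}
\int_GF\,ds\,d\omega=\int_Z\int_{G_z}F(s,z+b(s))\,ds\,dz .
\end{equation}

\begin{proof}
Write $y=(s,\omega)$. To \emph{split} an open definable set means to
replace it by finitely many disjoint open definable subsets whose union
has full measure. By (D1), every finite definable partition gives a
splitting. We shall split $X$ finitely many times, and $U$ will denote a
typical piece. Null sets and the region $s\le s_0$ are put into $\cE$,
so we are free to increase $s_0$.

\emph{Step 1: the curves $V_j$ for an arbitrary path.} Let
$W=(W_1,\dots,W_n)$ with $W_l\in\R^{d-1}$. For a function $F(y,W)$ which
does not depend on $W_n$, put
$$
\cD F=\partial_sF+\frac1s\Big(W_1\cdot\nabla_\omega F
+\sum_{l<n}W_{l+1}\cdot\nabla_{W_l}F\Big).
$$
If $\omega=\omega(s)$ is a path and $W_l=(s\partial_s)^l\omega$, then
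$\cD F$ is the derivative of $F$ along the path.

We work with rational functions of $W$ whose coefficients are definable
functions of $y\in U$. Whenever such a function is formed, we split $U$
so that each coefficient of its numerator and denominator is $C^1$, and
is either identically zero or nowhere zero.

If $\Phi\equiv0$ on $U$, take $G=U\cap\{s>s_0\}$ and $b=0$. Otherwise
let $V_1=\Phi$. Given $V_j\not\equiv0$, let $h_j$ be its first
coordinate which is not identically zero, and put
$\lambda_j=\cD h_j/h_j$. If $\lambda_j\equiv0$, we stop. If not, we
define
\begin{equation}\label{rec}
V_{j+1}=V_j-\lambda_j^{-1}\cD V_j ,
\end{equation}
and we stop if $V_{j+1}\equiv0$. The function $V_j$ depends only on
$y,W_1,\dots,W_{j-1}$. The coordinates of $V_{j+1}$ up to and including
the position of $h_j$ vanish identically. So the process stops at some
$j=r\le n$, with either $\lambda_r\equiv0$ or $V_{r+1}\equiv0$.

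Let $\cP$ be the finite list of numerators and denominators of the
nonzero coordinates of $V_j$ and $\cD V_j$, $j\le r$. For $P\in\cP$ and
$y\in U$, the polynomial $P(y,\cdot)$ is not zero.

\emph{Step 2: a family of paths.} Apply Lemma \ref{L7}, with
$\kappa=\alpha/2$, to the functions $F_j=\log|h_j|$ on the set where
$y\in U$, $|W|<1$ and no $P\in\cP$ vanishes. We obtain a function
$\tau$, which we may assume to be $C^{n+2}$. For $v=(v_0,\dots,v_n)$ in
the cube $Q=([-1,1]^{d-1})^{n+1}$, put
$$
b_v(s)=\tau(s)v_0+\sum_{i=1}^ns^{-i/(2n)}v_i,\qquad
W_l(s,v)=(s\partial_s)^lb_v(s).
$$
Both $W(s,v)$ and $s\partial_sW(s,v)$ tend to $0$ as $s\to\infty$,
uniformly in $v$. For fixed $s$ and $v_0$, the map
$(v_1,\dots,v_n)\mapsto W(s,v)$ is affine, with matrix
$$
\Big(\big(-\tfrac{i}{2n}\big)^l\,s^{-i/(2n)}\Big)_{1\le l,i\le n}.
$$
This is an invertible constant matrix of Vandermonde type times a
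diagonal matrix, so its inverse has norm $O(s^{1/2})$. Consequently
$P_y(v)=P(y,W(s,v))$ is a nonzero polynomial in $v$ for every $P\in\cP$
and $y\in U$. Let $\|\cdot\|$ be the supremum norm on $Q$. Since
$|\nabla_vP_y|\lesssim\|P_y\|$ on $Q$, we also have
\begin{equation}\label{gradW}
|\nabla_WP(y,W(s,v))|\lesssim s^{1/2}\|P_y\| .
\end{equation}

\emph{Step 3: the choice of a path.} Let $D\ge1$ bound the degrees of
the $P\in\cP$. There are a finite set $\cV\subset Q$ and $c_0>0$ with
the following property:
\begin{quote}
for any list of at most $|\cP|+n$ polynomials in $v$ of degree at most
$D$, there is a $v\in\cV$ with $|R(v)|\ge c_0\|R\|$ for every $R$ in the
list.
\end{quote}
To see this, take a grid $\cV$ on which no nonzero polynomial of degree
at most $(|\cP|+n)D$ vanishes identically. Omit the zero polynomials
from the list and normalize the others to have norm $1$. Their product
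is not zero, so by compactness its maximum modulus on $\cV$ is bounded
below. At a point of $Q$, each factor is at least as large in modulus as
the product.

Call $v\in\cV$ \emph{admissible at $y$} if $|P_y(v)|\ge c_0\|P_y\|$ for
all $P\in\cP$. After splitting, a single $v^*\in\cV$ is admissible at
all points of $U$. Put
$$
f_j(y)=F_j(y,W(s,v^*)).
$$
By \eqref{gradW}, $|\nabla_WF_j|\lesssim s^{1/2}$ at $(y,W(s,v^*))$.
This is at most $s$ for large $s$, and it also shows that
$\partial_sf_j=\partial_sF_j+O(s^{-1/2})$. Our choice of $\tau$
therefore gives, for $s>s_0$,
\begin{equation}\label{loj}
|\partial_sf_j|+|\tau'|\,|\nabla_\omega f_j|\ge\alpha/5
\qquad\text{wherever }f_j\le-\alpha s/2 .
\end{equation}

For fixed $y$, the function
$\ell_j(v)=\partial_sf_j+b_v'(s)\cdot\nabla_\omega f_j$ is affine in
$v$, and $\|\ell_j\|$ is at least the left side of \eqref{loj}. Apply
the property of $\cV$ to the list consisting of the $P_y$ and the
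$\ell_j$, and split once more. We obtain a single $v\in\cV$ which is
admissible at all points of $U$ and satisfies
$|\ell_j(v)|\ge c_0\|\ell_j\|$ on $U$ for all $j$.

Let $b=b_v$ and $c=c_0\alpha/10$. From now on $V_j$, $h_j$ and
$\lambda_j$ are evaluated at $W=W(s,v)$. A prime denotes differentiation
along the paths $(s,z+b(s))$, so that $\lambda_j=h_j'/h_j$ and
$f_j'=\ell_j(v)$. We have arranged that, on $U\cap\{s>s_0\}$,
\begin{gather}
|f_j'|\ge2c\qquad\text{wherever }f_j\le-\alpha s/2,\label{a}\\
\big|\log|h_j|-f_j\big|\le2\log(1/c_0).\label{b}
\end{gather}
The second inequality holds because both $v$ and $v^*$ are admissible.

\emph{Step 4: verification of the doubling condition.} Let
$U_z=\{s>s_0:(s,z+b(s))\in U\}$. The restrictions of our functions to
these paths form definable families. We claim that for $1\le j\le r$,
outside a subset of $U_z$ whose measure is bounded independently of $z$,
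\begin{equation}\label{ind}
|V_j|\le C_je^{-\alpha s}\qquad\text{and}\qquad|\lambda_j|\ge c .
\end{equation}

For $j=1$ the first inequality is our hypothesis. Suppose that it has
been proved for some $j$. At the points where it holds, \eqref{b} gives
$f_j\le-\alpha s/2$ if $s_0$ is large, and so $|f_j'|\ge2c$ by
\eqref{a}. By \eqref{b} and \eqref{slow}, the derivative of
$\log|h_j|-f_j$ is at most $c$ in modulus outside a set of bounded
measure. This proves the second inequality in \eqref{ind}.

Next apply \eqref{slow} to the coordinates of $e^{\alpha s}V_j$. It
shows that $|V_j'|\lesssim e^{-\alpha s}$ outside a further set of
bounded measure. If $j<r$, then \eqref{rec} gives the first inequality
for $j+1$. The claim follows by induction.

Let $G$ be the set of points of $U$ with $s>s_0$ at which
$|\lambda_j|\ge c$ for all $j\le r$. By the claim and Fubini's theorem,
$U\setminus G$ has finite measure, and we put it into $\cE$. If $G$ is
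not empty, then $\lambda_r\not\equiv0$, so $V_{r+1}\equiv0$. On each
interval of $G_z$, \eqref{rec} is then exactly \eqref{casc}. The uniform
bounds on the number of intervals and on the number of changes of
monotonicity follow from (D2). Finally, if the first coordinate of
$\Phi$ is not identically zero on $U$, then it is $h_1$. This gives the
last assertion.
\end{proof}

We can now prove Theorem \ref{T1}. In the coordinates \eqref{coord}, let
$\Phi(s,\omega)=\Gamma(t)$ if $|t|\le1$, and $\Phi=0$ otherwise. Since
$dt=e^{-ds}\,ds\,d\omega$, the contribution of our cone to $Mf(x)$ is at
most a constant times
$$
\sup_{a\ge0}\int_a^{a+1}\!\int|f(x-\Phi(s,\omega))|\,d\omega\,ds .
$$
Decompose $X$ by Proposition \ref{P8}. The part coming from $\cE$ is at
most the convolution of $|f|$ with a finite measure. By \eqref{fub}, the
part coming from a set $G$ is at most
$$
\int_Z\ \sup_a\int_{G_z\cap[a,a+1]}|f(x-\Phi(s,z+b(s)))|\,ds\,dz .
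$$
By Proposition \ref{P6}(a), the integrand has $L^p$ norm $O(\|f\|_p)$
uniformly in $z$. Since $Z$ is bounded, Minkowski's inequality finishes
the proof. \qed

\section{The proof of Theorems \ref{T2} and \ref{T3}}

Let $\psi$ be as in Theorem \ref{T2}. All integrals in $t$ are over the
unit ball. We write $(\xi,\eta)\in\R^d\times\R$ for the frequency
variables, and put
$$
E_j=\{t:2^{-j-1}<|\psi(t)|\le2^{-j}\},\qquad j\in\Z .
$$
We need three estimates for these sets. The first is
\begin{equation}\label{mass}
\int_{E_j}|t|^{-d}\,dt\le C .
\end{equation}
The second is that the operators
\begin{equation}\label{maxE}
\sup_j\int_{E_j}|f(x-(t,\psi(t)))|\frac{dt}{|t|^d},\qquad
\sup_j\int_{E_j}|f(x-(t,0))|\frac{dt}{|t|^d}
\end{equation}
are bounded on $L^p$ for $p>1$. The third is that there is a set $\cE'$
with $\int_{\cE'}|t|^{-d}dt<\infty$ such that, uniformly in $\xi$ and
$j$,
\begin{equation}\label{decay}
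\Big|\int_{E_j\setminus\cE'}e^{-i(\xi\cdot t+\eta\psi(t))}K(t)\,dt\Big|
\lesssim|2^{-j}\eta|^{-1/2}.
\end{equation}

For the first two, apply Proposition \ref{P8} to $\Phi=(\psi(t),t)$,
with $\psi$ as the first coordinate. By the last assertion of that
proposition, each interval of $G_z$ meets $E_j$ in an interval of length
at most $c^{-1}\log2$. So \eqref{mass} follows from \eqref{fub}. The
curves $(t,\psi)$ and $(t,0)$ are linear images of $\gamma$, and hence
are doubling. The bounds for \eqref{maxE} now follow from Proposition
\ref{P6}(a), just as in the proof of Theorem \ref{T1}.

To prove \eqref{decay}, use the coordinates \eqref{coord}. Let
$F=\log|\psi|$ on an open definable set of full measure in
$\{\psi\ne0\}$ on which $\psi$ is $C^2$. For large $s$, both $F$ and
$F+s$ are at most $-\epsilon s/2$. Apply Lemma \ref{L7} to these two
functions, with no variable $W$. We obtain $\tau$, $s_0$ and $c>0$ such
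that at each point with $s>s_0$ one of the following holds:
\begin{itemize}
\item[(1)] $|\tau'(s)|\,|\partial_iF|\ge c$ for some $i$, where
$\partial_i=\partial/\partial\omega_i$;
\item[(2)] $|F_s|\ge c$ and $|F_s+1|\ge c$.
\end{itemize}
Partition the points into definable sets according to which alternative
holds, and for which $i$. The region $s\le s_0$ is put into $\cE'$.

In case (1) we use the identity
$$
\partial_i^2\psi=\psi\,(\partial_iF)^2\big(1-\partial_i(1/\partial_iF)\big).
$$
Here $|1/\partial_iF|\le|\tau'(s)|/c$. By \eqref{slow}, the points where
$|\partial_i(1/\partial_iF)|\ge1/2$ meet each line parallel to the
$\omega_i$-axis in a set of measure $O(|\tau'(s)|)$. As $\tau'$ is
integrable, we may put them into $\cE'$. At the remaining points of
$E_j$ we have $|\partial_i^2\psi|\gtrsim2^{-j}|\tau'(s)|^{-2}$. By (D2)
these points form boundedly many intervals on each such line, and
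$\xi\cdot t$ is affine in $\omega_i$. So van der Corput's lemma bounds
the $\omega_i$ integral by $C|\tau'(s)|\,|2^{-j}\eta|^{-1/2}$.
Integration in the other variables gives the required estimate.

In case (2) let $r=e^{-s}$. Then
$$
r^2\partial_r^2\psi=\psi\,\big(F_s(F_s+1)-F_s^2\,\partial_s(1/F_s)\big).
$$
We have $|F_s(F_s+1)|\ge c'F_s^2$ with $c'=c/(1+c)$. By \eqref{slow},
the points where $|\partial_s(1/F_s)|\ge c'/2$ meet each ray in a set of
bounded measure in $s$, and we put them into $\cE'$. At the remaining
points of $E_j$ we have $r^2|\partial_r^2\psi|\gtrsim2^{-j}$. These
points form boundedly many intervals on each ray. Since $|F_s|\ge c$,
each interval has bounded length in $s$, so $r$ is comparable to a
constant on it. The function $\xi\cdot t$ is linear in $r$. Van der
Corput's lemma, with amplitude $1/r$, bounds the integral over each
interval by $C|2^{-j}\eta|^{-1/2}$. This completes the proof of
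\eqref{decay}.

We now decompose the multiplier $m$ of $H$. Let $\chi$ be a smooth even
function on $\R$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$.
Put $\theta_j(\eta)=\chi(2^{-j-1}\eta)-\chi(2^{-j}\eta)$, so that
$1-\chi(2^{-i}\eta)=\sum_{j\ge i}\theta_j(\eta)$. Then $m=m_0+m_1-m_2$,
where
\begin{align*}
m_0&=\text{p.v.}\int e^{-i\xi\cdot t}K(t)\,dt,\\
m_1&=\sum_j\int_{E_j}e^{-i\xi\cdot t}
\big(e^{-i\eta\psi(t)}-\chi(2^{-j}\eta)\big)K(t)\,dt,\\
m_2&=\sum_j\theta_j(\eta)\int_{\{|\psi|>2^{-j-1}\}}e^{-i\xi\cdot t}K(t)\,dt .
\end{align*}
By Calder\'on--Zygmund theory, $m_0$ is a multiplier of $L^p$ for
$1<p<\infty$.

The contribution of $\cE'$ to $m_1$ is the Fourier transform of a finite
measure. Write the rest as $\sum_j\widehat{\sigma_j}$. By \eqref{mass}
and \eqref{decay},
$$
|\widehat{\sigma_j}(\xi,\eta)|\lesssim\min(|2^{-j}\eta|,|2^{-j}\eta|^{-1/2}).
$$
The operator $\sup_j|\sigma_j|*|f|$ is controlled by the operators
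\eqref{maxE} and the Hardy--Littlewood maximal function in the last
variable. So \eqref{vv} holds for the $\sigma_j$ and all $1<p<\infty$.
By the Littlewood--Paley inequalities in $\eta$, the functions
$\sum_j\theta_{j+l}(\eta)\widehat{\sigma_j}$ are multipliers of $L^p$
uniformly in $l$. They are also $O(2^{-|l|/2})$. Interpolating and
summing in $l$ shows that $m_1$ is a multiplier of $L^p$ for
$1<p<\infty$.

For $k\ge0$ let
$R_{j,k}=\{t:2^{-k-1}<|t|\le2^{-k},\ |\psi(t)|>2^{-j-1}\}$. Then
$m_2=m_3+m_4$, where
\begin{align*}
m_3&=\sum_{j,k}\theta_j(\eta)\,\widehat{\kappa_{j,k}}(\xi),\qquad
\widehat{\kappa_{j,k}}(\xi)=\int_{R_{j,k}}
\big(e^{-i\xi\cdot t}-\chi(2^{-k}|\xi|)\big)K(t)\,dt,\\
m_4&=\sum_{j,k}\theta_j(\eta)\chi(2^{-k}|\xi|)\int_{R_{j,k}}K(t)\,dt .
\end{align*}
By (D2), each line meets $R_{j,k}$ in boundedly many points and
intervals. An integration by parts in the direction of the largest
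coordinate of $\xi$ gives
$$
|\widehat{\kappa_{j,k}}(\xi)|\lesssim\min(2^{-k}|\xi|,2^k|\xi|^{-1}).
$$
Convolution with $\kappa_{j,k}$ is dominated by the Hardy--Littlewood
maximal function on $\R^d$, uniformly in $j$ and $k$. Hence, by
\eqref{vv} and the two-parameter Littlewood--Paley inequalities, the
functions
$$
\sum_{j,k}\theta_j(\eta)\theta_{k+l}(|\xi|)\widehat{\kappa_{j,k}}(\xi)
$$
are multipliers of $L^p$ uniformly in $l$. They are $O(2^{-|l|})$, and
so $m_3$ is also a multiplier of $L^p$ for $1<p<\infty$.

It remains to examine $m_4$. Put $\vartheta_{-1}(\xi)=\chi(|\xi|)$, and
$\vartheta_l(\xi)=\theta_l(|\xi|)$ for $l\ge0$. Then
$\chi(2^{-k}|\xi|)=\sum_{-1\le l<k}\vartheta_l(\xi)$, and therefore
$$
m_4(\xi,\eta)=\sum_j\sum_{l\ge-1}\cK(2^{-l-1},2^{-j-1})\,
\vartheta_l(\xi)\theta_j(\eta).
$$
If (iii) holds, the coefficients are bounded. Then $m_4$ is a multiplier
of $L^p$, $1<p<\infty$, by the two-parameter Littlewood--Paley
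inequalities. Thus (iii) implies (ii), and clearly (ii) implies (i).

Suppose that (i) holds. Then $m$ is essentially bounded, and hence so is
$m_4$. Now $m_4$ is continuous for $\eta\ne0$, and its value at
$|\xi|=2^{l+1}$, $\eta=2^{j+1}$ is $\cK(2^{-l-1},2^{-j-1})$. So $\cK$ is
bounded at dyadic arguments. Replacing $a$ and $b$ by neighboring powers
of $2$ changes $\cK(a,b)$ by a bounded amount, by the homogeneity of $K$
and \eqref{mass}. This gives (iii) and proves Theorem \ref{T2}.

We turn to Theorem \ref{T3}. We must verify (iii) for the function
$\varphi\circ\psi$. Fix $a$ and $b$. By (D2), the set
$\{u:|\varphi(u)|>b\}$ consists of boundedly many points and intervals.
So the characteristic function of
$\{|t|\le a,\ |\varphi(\psi(t))|>b\}$ is a sum, with signs, of boundedly
many characteristic functions of sets
$$
B=\{|t|\le a,\ \psi(t)\le u\}\quad\text{or}\quad
B=\{|t|\le a,\ \psi(t)<u\},\qquad u\le\infty .
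$$
This sum vanishes in some ball $|t|\le a_0$. It therefore suffices to
bound $\int_{B\cap\{|t|>a_0\}}K$ uniformly in $B$ and $a_0$.

We may assume that $B$ has positive measure. It is convex, and
$cB\subset B\cap(-B)$. By John's theorem, its radial function satisfies
$R(\theta)\sim|A\theta|^{-1}$ on the unit sphere, for some invertible
matrix $A$ and with constants depending only on $c$ and $d$. There is a
unit vector $e$ with $\|A\|\,|\theta\cdot e|\le|A\theta|\le\|A\|$. Since
$K$ has mean value zero,
$$
\int_{B\cap\{|t|>a_0\}}K\,dt=\int_{|\theta|=1}K(\theta)
\Big(\log^+\frac{R(\theta)}{a_0}-\log^+\frac1{a_0\|A\|}\Big)\,d\theta .
$$
The expression in parentheses is at most $C+\log(1/|\theta\cdot e|)$ in
modulus, and this is integrable on the sphere. The proof of Theorem
\ref{T3} is complete. \qed

\section{Proof of Theorems \ref{T4} and \ref{T5}}

The multiplier of $H$ is
$$
m(\zeta)=\int_{|t|\le1}\big(e^{-i\zeta\cdot\Gamma(t)}-1\big)K(t)\,dt .
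$$
By \eqref{holder} the integral converges absolutely and $m$ is
continuous. So $H$ is bounded on $L^2$ exactly when $m$ is bounded. We
have
\begin{multline*}
m(\zeta)+\int_{\{|t|\le1,\ |\zeta\cdot\Gamma(t)|>1\}}K(t)\,dt\\
=\int_{|t|\le1}\big[e^{-i\zeta\cdot\Gamma(t)}
-\one_{\{|\zeta\cdot\Gamma(t)|\le1\}}\big]K(t)\,dt ,
\end{multline*}
and Theorem \ref{T4} will follow if the right side is bounded uniformly
in $\zeta$.

Take $\Phi$ as in the proof of Theorem \ref{T1} and apply Proposition
\ref{P8}. The set $\cE$ contributes a bounded amount. By \eqref{fub}, a
set $G$ contributes
$$
\int_Z\int_{G_z}\beta_z(s)\big[e^{-i\zeta\cdot\gamma(s)}
-\one_{\{|\zeta\cdot\gamma(s)|\le1\}}\big]\,ds\,dz,\qquad
\beta_z(s)=K(1,z+b(s)).
$$
Since $K$ is $C^1$ and $b'$ is integrable, $\sup|\beta_z|$ and
$\int|\beta_z'|$ are bounded uniformly in $z$. The inner integral
converges absolutely, so we may exhaust each interval of $G_z$ by
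compact intervals and apply Proposition \ref{P6}(b). This proves Theorem
\ref{T4}.

If $\Gamma$ and $K$ are odd, then
$$
m(\zeta)=-i\int_{|t|\le1}\sin(\zeta\cdot\Gamma(t))K(t)\,dt .
$$
Use the same decomposition. The set $\cE$ contributes the Fourier
transform of a finite measure. By Proposition \ref{P6}(c), the integrals
over $G_z$ are multipliers of $L^p$ uniformly in $z$. Integration over
$Z$ proves Theorem \ref{T5}. \qed

\section{Appendix}

Here we prove the inequality used in section 2. The argument is Rota's,
as presented in \cite[Ch.~IV]{St1}.

\begin{lemma}\label{L9}
Let $A_j$, $j\in\Z$, be a monotone sequence of nonnegative quadratic
forms on $\R^n$, and let $S_j$ be the operator with multiplier
$e^{-A_j}$. For $1<p<\infty$,
$$
\Big\|\sup_j|S_jf|\Big\|_p+
\Big\|\Big(\sum_j|S_jf-S_{j+1}f|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p ,
$$
where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
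We may assume that the sequence is increasing and that $0\le j\le J$. On
a probability space $\Omega$, choose centered Gaussian vectors $Z_j$
such that $Z_0,Z_1-Z_0,\dots,Z_J-Z_{J-1}$ are independent and
$\mathbb E\,e^{i\zeta\cdot Z_j}=e^{-A_j(\zeta)/2}$. On the
$\sigma$-finite measure space $\R^n\times\Omega$, let $Y_j=x+Z_j$. Let
$\mathcal F_j$ be generated by $Y_j,\dots,Y_J$. These $\sigma$-algebras
are $\sigma$-finite and decrease with $j$.

By the translation invariance of Lebesgue measure, the conditional
expectation of $f(x)$ given $\mathcal F_j$ is $(S_j^{1/2}f)(Y_j)$, where
$S_j^{1/2}$ has multiplier $e^{-A_j/2}$. The conditional expectation of
this function given $x$ is $S_jf(x)$. Conditional expectation is a
contraction on $L^p(\ell^\infty)$ and on $L^p(\ell^2)$. So the lemma
follows from Doob's maximal inequality and Burkholder's square function
inequality for martingales.
\end{proof}

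\end{document}
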